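\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Decomposition thresholds for large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{decomposition threshold} $\delta_{K_r}$ is the least real number such that every $n$-vertex graph with minimum degree at least $(\delta_{K_r}+o(1))n$ which meets the necessary divisibility conditions can have its edges partitioned into copies of $K_r$. Delcourt and Postle recently proved that $\delta_{K_3}=\frac34$. For large $r$, the known bounds place $r(1-\delta_{K_r})$ between $0.01$ and $2\sqrt2-2+o(1)\approx 0.828$.

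We prove that $r(1-\delta_{K_r})$ converges, identify the limit as the optimal constant in a problem on random sets with prescribed pair correlations, and show that this constant is at least $\frac23$. This determines $1-\delta_{K_r}$ to within a factor of $1.25$ for large $r$, and $1-\delta_F$ to within a factor of $\frac32+o(1)$ for every graph $F$ of large chromatic number. We also prove that $\delta_{K_r}\leq 1-\frac1{3r}$, which improves the known bound for every $r\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{$F$-decomposition} of a graph $G$ is a partition of $E(G)$ into copies of $F$. One can exist only if $G$ is \emph{$F$-divisible}, meaning that $e(F)$ divides $e(G)$ and the greatest common divisor of the degrees of $F$ divides every degree of $G$. By a theorem of Wilson \cite{Wil}, divisibility is sufficient when $G$ is a large complete graph. A central problem of extremal design theory asks how far the minimum degree of $G$ can be lowered before this fails.

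The \emph{decomposition threshold} $\delta_F$ is the infimum of all $\delta$ for which every sufficiently large $F$-divisible graph $G$ with $\delta(G)\geq\delta|V(G)|$ has an $F$-decomposition. A \emph{fractional $F$-decomposition} gives non-negative weights to the copies of $F$ in $G$ so that each edge receives total weight $1$, and the \emph{fractional decomposition threshold} $\delta_F^*$ is defined in the same way from this notion. The following result shows that fractional clique decompositions control the problem for all graphs.

\begin{theorem}[Glock, K\"uhn, Lo, Montgomery, and Osthus \cite{GKLMO}]\label{T:reduction}
For all $r\geq3$, we have $\delta_{K_r}=\delta^*_{K_r}$. Moreover, any graph $F$ of chromatic number $r$ satisfies $\delta_F\leq\max\{\delta^*_{K_r},1-\frac1{r+1}\}$.
\end{theorem}

Much is now known when the chromatic number is small. The thresholds of bipartite graphs were found in \cite{GKLMO}. Delcourt and Postle \cite{DP} proved Nash-Williams' conjecture, and in particular that $\delta_{K_3}=\frac34$. Granet and Horsley \cite{GH} showed that $\delta_{C_\ell}=\frac{\ell}{2\ell-2}$ for odd $\ell\geq73$. The remaining odd cycles were settled by Hou, Hu, and Wang \cite{HHW} and by Granet, Horsley, and Santrio \cite{GHS}.

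Larger cliques are far less well understood. It was long conjectured that $\delta_{K_r}=1-\frac1{r+1}$, but Delcourt, Henderson, Lesgourgues, and Postle \cite{DHLP} found counterexamples for every $r\geq4$. In the other direction, a sequence of bounds (see \cite{BKLMO}) led to the theorem of Montgomery \cite{Mon} that $\delta_{K_r}\leq1-\frac1{100r}$. To our knowledge, this has been improved only for $r=4$, where Zhang and Ge obtained $\delta_{K_4}\leq1-\frac2{33}$ (see \cite{GH}). For large $r$, the results of \cite{Mon,DHLP} give
\[0.01\leq r(1-\delta_{K_r})\leq 2\sqrt2-2+o(1),\]
and these bounds differ by a factor of more than $80$.

In this paper, we show that $r(1-\delta_{K_r})$ has a limit and reduce this factor to less than $1.25$. The limit has a description in which $r$ does not appear. A \emph{weighted graph} $(p,g)$ on a finite set $V$ consists of vertex weights $p_x\geq0$ and densities $g_{xy}=g_{yx}\in[0,1]$ with $g_{xx}=0$. Its \emph{defect} is
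\[\max_{x\in V}\sum_{y\in V}p_y(1-g_{xy}).\]
We call it \emph{realisable} if there is a random subset $S$ of $V$ such that
\[\Prob(x\in S)=p_x\qquad\text{and}\qquad\Prob(x,y\in S)=p_xp_yg_{xy}\]
for all $x$ and all $y\neq x$. When $g$ is the adjacency matrix of a graph, this asks for a random clique in which any two adjacent vertices appear independently. Let $c_*$ be the supremum of all $c$ such that every weighted graph of defect at most $c$ is realisable.

\begin{theorem}\label{T:main}
As $r\to\infty$, we have $\delta_{K_r}=1-\frac{c_*+o(1)}{r}$. Moreover, $\frac23\leq c_*\leq2\sqrt2-2$.
\end{theorem}

The upper bound on $c_*$ is a reformulation of the construction in \cite{DHLP}. The new parts are the asymptotic formula and the lower bound. We do not determine the exact value of $c_*$, and we return to this question in Section~\ref{sec:conclusion}.

Realisability has been studied in statistical physics. For translation-invariant point processes, Ambartzumian and Sukiasian \cite{AS} and Kuna, Lebowitz, and Speer \cite{KLS} established it under a condition which corresponds to defect at most $1/e$. Their construction prescribes all higher correlations by a product formula. Ours is different and leaves the higher correlations free.

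Theorem~\ref{T:main} says nothing about any particular $r$, so we complement it with an explicit bound.

\begin{theorem}\label{T:all}
For all $r\geq4$, every $n$-vertex graph with minimum degree at least $(1-\frac1{3r})n$ has a fractional $K_r$-decomposition. Hence $\delta_{K_r}\leq1-\frac1{3r}$.
\end{theorem}

Through Theorem~\ref{T:reduction}, both results apply to arbitrary graphs.

\begin{cor}\label{C:F}
Any graph $F$ of chromatic number $\chi\geq4$ satisfies
\[1-\frac1{\chi-1}\leq\delta_F\leq1-\frac{\max\{\frac13,\frac23-o(1)\}}{\chi},\]
where the $o(1)$ term depends only on $\chi$ and tends to $0$ as $\chi\to\infty$.
\end{cor}

Section~\ref{sec:sketch} outlines the arguments and Section~\ref{sec:prelim} contains notation and tools. We prove the lower bound on $c_*$ in Section~\ref{sec:real} and relate $c_*$ to decompositions in Section~\ref{sec:large}. Section~\ref{sec:all} treats cliques of arbitrary size. The results above are then derived in Section~\ref{sec:conclusion}.

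\section{Proof overview}\label{sec:sketch}

\subsection{General strategy}

As in \cite{Mon}, we view a fractional $K_r$-decomposition as a random $r$-clique which contains each edge with the same probability. Cliques with more than $r$ vertices are just as useful, since they decompose fractionally into copies of $K_r$.

Suppose each vertex of an $n$-vertex graph has at most $\frac{cn}{r}$ non-neighbours, where $c<c_*$. If we give each vertex a weight slightly larger than $\frac rn$, we obtain a realisable weighted graph. The resulting random clique covers the edges uniformly and, by Chebyshev's inequality, has fewer than $r$ vertices with probability $O(\frac1r)$. We show by duality that these small cliques are harmless when $n=o(r^{3/2})$, and we reduce to this case by sampling. Neither step loses a constant factor.

\subsection{Finding a suitable random set}

To prove that $c_*\geq\frac23$, we use induction on the number of vertices. A natural step is to place a vertex $z$ in $S$, discard its non-neighbours, and realise what remains. The difficulty is that two vertices with common non-neighbours tend to be discarded together, so they become positively correlated. To cancel this, we must lower the density between them, and this increases the defect.

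We use two ideas to limit the increase. First, a vertex which survives the choice of $z$ has lost some non-neighbours, and so has room for new ones. Whenever a vertex $v$ is discarded, we use this room to lower the densities among the non-neighbours of $v$, much as in the star--mesh transformation of electrical networks. The correlation left uncancelled is then measured by the edge density minus the triangle density among these non-neighbours, which is at most $\frac12$.

Second, the last bound holds only on average over the affected vertices. We therefore prove a stronger statement, in which the defect is replaced by the largest eigenvalue $\lambda$ of the complement. The first-order change in $\lambda$ is an average of exactly the required kind. It turns out to be at most a positive multiple of $\frac12\lambda^2-\lambda(1-\lambda)$, which is negative for $0<\lambda<\frac23$.

\section{Preliminaries}\label{sec:prelim}

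\subsection{Notation}

\subsubsection{Weighted graphs}
Let $(p,g)$ be a weighted graph on $V$. We always write $h_{xy}\coloneqq1-g_{xy}$, so $h_{xx}=1$, and $a_x\coloneqq\sum_yp_yh_{xy}$, so the defect is $\max_xa_x$. Unless stated otherwise, each summation variable ranges independently over $V$. We call $(p,g)$ \emph{normalised} if $\sum_xp_x=1$.

Let $\lambda(p,g)$ be the largest eigenvalue of the symmetric matrix $(\sqrt{p_xp_y}\,h_{xy})$, or $0$ if $V$ is empty. Note that $p_x\leq\lambda(p,g)$ for all $x$. For any positive vector $\xi$, the non-negative matrix $(h_{xy}p_y\xi_y/\xi_x)$ has the same eigenvalues. Considering its row sums, we see that
\begin{equation}\label{E:test}
\lambda(p,g)\leq\max_x\frac1{\xi_x}\sum_yp_yh_{xy}\xi_y.
\end{equation}
In particular, $\lambda(p,g)$ is at most the defect.

\subsubsection{Moment vectors}
The \emph{moment vector} of a random set $S\subseteq V$ has coordinates $\Prob(x\in S)$ for $x\in V$ and $\Prob(x,y\in S)$ for $xy\in\binom V2$. These vectors form a polytope $\R(V)$. We let $m(p,g)$ be the vector with coordinates $p_x$ and $p_xp_yg_{xy}$. Thus $(p,g)$ is realisable if and only if $m(p,g)\in\R(V)$.

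\subsubsection{Fractional decompositions}
Let $\C_r(V)$ be the closed convex cone of all vectors $\phi$ indexed by $\binom V2$ for which there are weights $\omega_K\geq0$, $K\in\binom Vr$, with $\phi_{xy}=\sum_{K\ni x,y}\omega_K$ for all $xy$. A weighted graph is \emph{$r$-decomposable} if $(p_xp_yg_{xy})\in\C_r(V)$. This property is unaffected by scaling $p$. Let $\gamma_r$ be the infimum of the defects of the normalised weighted graphs which are not $r$-decomposable.

An $n$-vertex graph $G$ corresponds to the normalised weighted graph in which $p_x=\frac1n$ and $g$ is the adjacency matrix. This has defect $1-\frac{\delta(G)}n$, and it is $r$-decomposable if and only if $G$ has a fractional $K_r$-decomposition.

\subsection{Thresholds for weighted graphs}

Allowing weights does not change the threshold. The blow-up used below to ensure divisibility is taken from \cite{DHLP}.

\begin{lemma}\label{L:weighted}
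For all $r\geq3$, we have $\delta_{K_r}=1-\gamma_r$.
\end{lemma}

\begin{proof}
The correspondence above and Theorem~\ref{T:reduction} give $\delta_{K_r}=\delta^*_{K_r}\leq1-\gamma_r$.

Conversely, let $(p,g)$ be normalised with defect $\gamma<1-\delta_{K_r}$. Split $n$ vertices into independent sets $V_x$ of sizes $p_xn+O(1)$, and include each edge between $V_x$ and $V_y$ independently with probability $g_{xy}$. By the Chernoff bound, some outcome has minimum degree at least $(1-\gamma-o(1))n$ and has $(p_xp_yg_{xy}+o(1))n^2$ edges between $V_x$ and $V_y$ for all $x\neq y$.

Replace each vertex by an independent set of size $r(r-1)$. The new graph is $K_r$-divisible and has the same ratio of minimum degree to order, so it has a $K_r$-decomposition when $n$ is large. Each clique meets $r$ distinct classes, so the vector of edge counts between classes lies in $\C_r(V)$. Rescaling and letting $n\to\infty$ shows that $(p,g)$ is $r$-decomposable. Hence $\gamma_r\geq1-\delta_{K_r}$.
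\end{proof}

\subsection{Bollob\'as' inequality}

The next lemma follows from the lower bound of Bollob\'as \cite{Bol} on the number of triangles in a graph. We include his symmetrisation argument so that the weighted form can be checked directly.

\begin{lemma}\label{L:triangles}
Let $(\mu,g)$ be a normalised weighted graph on $V$, and let $\eps\colon V\to\mathbb R$. If $x,y,z$ are chosen independently according to $\mu$, then
\[\E\bigl[g_{xy}-(1-\eps(z))g_{xy}g_{xz}g_{yz}-\eps(z)^2\bigr]\leq\tfrac12.\]
\end{lemma}

\begin{proof}
Let $t(z)\coloneqq\E[g_{xy}g_{xz}g_{yz}\mid z]\in[0,1]$. Since $\eps(z)t(z)-\eps(z)^2\leq\frac14t(z)^2\leq\frac14t(z)$, it is enough to show that
\[\Phi\coloneqq\E\bigl[g_{xy}-\tfrac34g_{xy}g_{xz}g_{yz}\bigr]\leq\tfrac12.\]
Terms with a repeated vertex vanish, so $\Phi$ is affine in each density and in each vertex weight. We may therefore assume that $g$ is the adjacency matrix of a graph. Choose $\mu$ to maximise $\Phi$ and, subject to this, to have the smallest possible support.

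For distinct $u,v$ in the support, write $\Phi=A+B\mu_u+C\mu_v+D\mu_u\mu_v$, where the coefficients depend only on the other weights. If $D\leq0$, we could move all the weight of one of $u,v$ to the other without decreasing $\Phi$. Hence $D>0$, and so $g_{uv}=1$. The support is thus a clique. This gives $B=C$, and then $\mu_u=\mu_v$ by maximality. If the support has size $k$, we obtain
\[\Phi=\frac{k-1}k-\frac{3(k-1)(k-2)}{4k^2}=\frac12-\frac{(k-2)(k-3)}{4k^2}\leq\frac12.\qedhere\]
\end{proof}

\section{Random sets with prescribed correlations}\label{sec:real}

The aim of this section is the following spectral criterion.

\begin{theorem}\label{T:real}
Every weighted graph $(p,g)$ with $\lambda(p,g)\leq\frac23$ is realisable.
\end{theorem}

\subsection{Notation and preliminaries}

Call $(p,g)$ \emph{irreducible} if $V\neq\emptyset$, every $p_x$ is positive, and the pairs $xy$ with $h_{xy}>0$ form a connected graph on $V$. For Lemmas~\ref{L:link}--\ref{L:eigen}, fix an irreducible $(p,g)$ and let $\lambda\coloneqq\lambda(p,g)>0$. By the Perron--Frobenius theorem, $\lambda$ is a simple eigenvalue and there is a positive vector $\xi$ such that
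\begin{equation}\label{E:perron}
\sum_yp_yh_{xy}\xi_y=\lambda\xi_x\quad\text{for all }x,\qquad\text{and}\qquad\sum_xp_x\xi_x^2=1.
\end{equation}
For $v,z\in V$, define
\[\mu_v(z)\coloneqq\frac{p_zh_{vz}\xi_z}{\lambda\xi_v},\qquad
\eps_v(z)\coloneqq\max\Bigl\{0,1-\frac{\xi_z}{\xi_v}\Bigr\},\qquad
\tau_{vz}\coloneqq\frac1\lambda\min\Bigl\{1,\frac{\xi_v}{\xi_z}\Bigr\}.\]
By \eqref{E:perron}, each $\mu_v$ is a probability distribution. We write $\E_v$ for the expectation over independent $x,y,z$ with this distribution. From the definitions,
\begin{equation}\label{E:tau}
p_z\xi_z^2h_{vz}\tau_{vz}=\mu_v(z)\,\xi_v\min\{\xi_z,\xi_v\}=\xi_v^2\,\mu_v(z)(1-\eps_v(z)).
\end{equation}
On a first reading it may help to assume that all the $a_x$ are equal. Then $\xi$ is constant, $\eps_v=0$, and $\tau_{vz}=\frac1\lambda$.

\subsection{Choosing one vertex}

For each $z\in V$, we now describe what remains after $z$ is placed in the random set. Let
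\[\eta^z_{xy}\coloneqq\sum_vp_vh_{vx}h_{vy}h_{vz}\tau_{vz},\qquad
p^z_x\coloneqq p_xg_{zx},\qquad g^z_{xy}\coloneqq g_{xy}(1-\eta^z_{xy}).\]
The weights $p^z$ discard the non-neighbours of $z$, including $z$ itself. The next lemma shows that this makes enough room for the reduction in densities.

\begin{lemma}\label{L:link}
For each $z\in V$, the pair $(p^z,g^z)$ is a weighted graph with $p^z_z=0$ and $\lambda(p^z,g^z)\leq\lambda$.
\end{lemma}

\begin{proof}
By \eqref{E:perron}, we have $0\leq\eta^z_{xy}\leq\sum_vp_vh_{vz}\xi_v/(\lambda\xi_z)=1$. So $(p^z,g^z)$ is a weighted graph, and $p_z^z=p_zg_{zz}=0$. Since $1-g^z_{xy}\leq h_{xy}+\eta^z_{xy}$, each $x\in V$ satisfies
\begin{align*}
\sum_yp^z_y(1-g^z_{xy})\xi_y
&\leq\sum_yp_y(1-h_{zy})h_{xy}\xi_y+\sum_yp_y\eta^z_{xy}\xi_y\\
&=\lambda\xi_x-\sum_vp_vh_{vx}h_{vz}\xi_v+\sum_vp_vh_{vx}h_{vz}\tau_{vz}\lambda\xi_v\leq\lambda\xi_x,
\end{align*}
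where we used \eqref{E:perron} and then $\lambda\tau_{vz}\leq1$. Now apply \eqref{E:test}.
\end{proof}

If $S^z$ realises $(p^z,g^z)$, then $S^z\cup\{z\}$ has the moment vector $m^z$ given by
\begin{equation}\label{E:mz}
\begin{split}
m^z_x&\coloneqq p_xg_{zx}+\one_{z=x},\\
m^z_{xy}&\coloneqq p_xp_yg_{xy}g_{zx}g_{zy}(1-\eta^z_{xy})+\one_{z=x}\,p_yg_{xy}+\one_{z=y}\,p_xg_{xy}.
\end{split}
\end{equation}

\subsection{Perturbing the weighted graph}

Suppose that we use $S^z\cup\{z\}$ with a small probability $tp_z\xi_z^2$ for each $z$. In the remaining event, we must realise a slightly different weighted graph in order to compensate. To describe it to first order, let
\begin{align*}
u_x&\coloneqq\sum_zp_z\xi_z^2h_{zx}-\xi_x^2,\\
\ell_{xy}&\coloneqq\sum_vp_v\xi_v^2h_{vx}h_{vy}-\sum_zp_z\xi_z^2g_{zx}g_{zy}\eta^z_{xy},
\end{align*}
and set $p_x(t)\coloneqq p_x(1+tu_x)$ and $g_{xy}(t)\coloneqq g_{xy}(1-t\ell_{xy})$. The quantity $\ell_{xy}$ is the uncancelled correlation from Section~\ref{sec:sketch}. Expanding $\eta^z_{xy}$ and using \eqref{E:tau}, we find that
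\begin{equation}\label{E:ell}
\ell_{xy}=\sum_vp_v\xi_v^2h_{vx}h_{vy}\Bigl(1-\sum_z\mu_v(z)(1-\eps_v(z))g_{zx}g_{zy}\Bigr)\geq0.
\end{equation}
Hence $(p(t),g(t))$ is a weighted graph for all sufficiently small $t\geq0$.

\begin{lemma}\label{L:moments}
The derivative of $m(p(t),g(t))$ at $t=0$ is $\sum_zp_z\xi_z^2\,(m(p,g)-m^z)$.
\end{lemma}

\begin{proof}
By \eqref{E:mz}, the coordinate of this sum at a vertex $x$ is
\[p_x\sum_zp_z\xi_z^2h_{zx}-p_x\xi_x^2=p_xu_x.\]
Since $1-g_{zx}g_{zy}=h_{zx}+h_{zy}-h_{zx}h_{zy}$, its coordinate at a pair $xy$ is
\[p_xp_yg_{xy}\Bigl(\sum_zp_z\xi_z^2\bigl(1-g_{zx}g_{zy}+g_{zx}g_{zy}\eta^z_{xy}\bigr)-\xi_x^2-\xi_y^2\Bigr)=p_xp_yg_{xy}(u_x+u_y-\ell_{xy}).\]
These are the derivatives at $0$ of $p_x(t)$ and $p_x(t)p_y(t)g_{xy}(t)$.
\end{proof}

We next show that the perturbation lowers the eigenvalue when $\lambda<\frac23$. If $\xi$ is not constant, the factor $1-\eps_v(z)$ in \eqref{E:ell} weakens the cancellation. However, the change in vertex weights then gives an extra gain of $\eps_v(z)^2$, and Lemma~\ref{L:triangles} shows that this is enough.

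\begin{lemma}\label{L:eigen}
The derivative of $\lambda(p(t),g(t))$ at $t=0$ is at most $\lambda(\frac32\lambda-1)\sum_vp_v\xi_v^4$.
\end{lemma}

\begin{proof}
The matrix defining $\lambda(p(t),g(t))$ is smooth in $t$ near $0$, and its derivative at $0$ has entries
\[\sqrt{p_xp_y}\,\bigl(\tfrac12(u_x+u_y)h_{xy}+g_{xy}\ell_{xy}\bigr).\]
The eigenvalue $\lambda$ is simple, with unit eigenvector $(\sqrt{p_x}\,\xi_x)$. So the required derivative exists and, by \eqref{E:perron}, equals
\begin{equation}\label{E:derivative}
\lambda\sum_xp_x\xi_x^2u_x+\sum_{x,y}p_xp_y\xi_x\xi_yg_{xy}\ell_{xy}.
\end{equation}

To evaluate the first term, use \eqref{E:perron} and the symmetry of $h$ to obtain
\begin{align*}
\lambda\sum_vp_v\xi_v^4-\sum_{v,z}p_vp_zh_{vz}\xi_v^2\xi_z^2
&=\frac12\sum_{v,z}p_vp_zh_{vz}\xi_v\xi_z(\xi_v-\xi_z)^2\\
&=\sum_{v,z}p_vp_zh_{vz}\xi_v^3\xi_z\,\eps_v(z)^2
=\lambda\sum_vp_v\xi_v^4\,\E_v[\eps_v(z)^2].
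\end{align*}
By the definition of $u$, the first term of \eqref{E:derivative} is therefore
\[\sum_vp_v\xi_v^4\bigl(\lambda^2-\lambda-\lambda^2\,\E_v[\eps_v(z)^2]\bigr).\]
By \eqref{E:ell} and the identity $p_xh_{vx}\xi_x=\lambda\xi_v\mu_v(x)$, the second term is
\[\lambda^2\sum_vp_v\xi_v^4\,\E_v\bigl[g_{xy}-(1-\eps_v(z))g_{xy}g_{xz}g_{yz}\bigr].\]
Adding these and applying Lemma~\ref{L:triangles} for each $v$, we see that \eqref{E:derivative} is at most $\sum_vp_v\xi_v^4(\lambda^2-\lambda+\frac12\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:real}]
Scaling $p$ scales $\lambda(p,g)$ by the same factor, and $\R(V)$ is closed. So it suffices to fix $0<c<\frac23$ and prove that $\lambda(p,g)\leq c$ implies realisability. We use induction on $|V|$, the empty case being trivial.

Let $\mathcal K$ be the set of weighted graphs on $V$ with $\lambda(p,g)\leq c$. This set is compact, as all vertex weights are at most $c$. By induction, any member of $\mathcal K$ with a vertex of weight $0$ is realisable. The same is true of any member for which $V$ splits into two non-empty parts with $h=0$ between them: both parts have eigenvalue at most $c$, and we can take the union of independent realisations. Thus every non-realisable member of $\mathcal K$ is irreducible.

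Suppose that such a member exists. Then there is an affine function $Q$ which is non-negative on $\R(V)$ and negative at $m(p,g)$ for some $(p,g)\in\mathcal K$. Choose $(p,g)\in\mathcal K$ to minimise $Q(m(p,g))$. It is not realisable, so it is irreducible and the lemmas above apply.

By Lemma~\ref{L:link}, each $(p^z,g^z)$ lies in $\mathcal K$ and has a vertex of weight $0$, so it is realisable. Hence $m^z\in\R(V)$ and $Q(m^z)\geq0$. By Lemma~\ref{L:moments}, the derivative of $Q(m(p(t),g(t)))$ at $0$ is
\[\sum_zp_z\xi_z^2\bigl(Q(m(p,g))-Q(m^z)\bigr)<0.\]
By Lemma~\ref{L:eigen}, the derivative of $\lambda(p(t),g(t))$ at $0$ is negative too. For small $t>0$, the weighted graph $(p(t),g(t))$ therefore lies in $\mathcal K$ and gives a smaller value of $Q$, contrary to our choice.
\end{proof}

\section{The case of large cliques}\label{sec:large}

We now show that $r\gamma_r\to c_*$.

\subsection{From random sets to decompositions}

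We begin with host graphs that have few vertices. If there is no decomposition, then some edge weighting is negative on the host graph but non-negative on all sets of size at least $r$. Let $T$ be the most negative set. Raising or lowering the vertex weights on $T$ at random adds a small multiple of the clique on $T$ to the pair probabilities. This contribution outweighs that of all the undersized outcomes of the random set.

\begin{lemma}\label{L:small}
Let $0<c<c_*$ and $0<\eps\leq1$, and let $r\geq3$ and $n$ be positive integers with $2n^2\leq\eps^4r^3$. Let $f\colon[n]^2\to[0,1]$ be symmetric with zero diagonal, and suppose that $\sum_j(1-f_{ij})\leq\frac{cn}{(1+3\eps)r}$ for all $i\in[n]$. Then $f\in\C_r([n])$.
\end{lemma}

\begin{proof}
Suppose not. By Farkas' lemma, there are real numbers $w_{ij}$, $i<j$, such that $\sum_{i<j}w_{ij}f_{ij}<0$ and $w(K)\geq0$ for all $r$-sets $K$. Here $w(K)$ is the sum of $w$ over the pairs in $K$. By averaging over $r$-subsets, $w(K)\geq0$ whenever $|K|\geq r$. Choose $T\subseteq[n]$ to minimise $w(T)$, and let $W\coloneqq-w(T)\geq0$.

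Set $\pi\coloneqq(1+2\eps)\frac rn$, $\sigma\coloneqq\eps\frac rn$, and $p^\pm_i\coloneqq\pi\pm\sigma\one_{i\in T}$. Let
\[g_{ij}\coloneqq\frac{\pi^2f_{ij}+\sigma^2}{\pi^2+\sigma^2}\quad\text{for distinct }i,j\in T,\]
and $g_{ij}\coloneqq f_{ij}$ otherwise. Then $f\leq g\leq1$, so both $(p^+,g)$ and $(p^-,g)$ have defect at most $c$. Let $S^+$ and $S^-$ realise them, and let $S$ be one of these two sets, chosen by a fair coin. For $i\neq j$, we have
\[\Prob(i,j\in S)=(\pi^2+\sigma^2\one_{i,j\in T})g_{ij}=\pi^2f_{ij}+\sigma^2\one_{i,j\in T}.\]
It follows that $\E[w(S)]<-\sigma^2W$.

On the other hand, $|S^\pm|$ has mean $M\geq(1+\eps)r$. Its variance is at most $M$, because $g\leq1$. By Chebyshev's inequality,
\[\Prob(|S^\pm|<r)\leq\frac{M}{(M-r)^2}\leq\frac{2}{\eps^2r}\leq\sigma^2.\]
Thus $\E[w(S)]\geq-W\,\Prob(|S|<r)\geq-\sigma^2W$, a contradiction.
\end{proof}

For a general host, we average over small random subgraphs, a device also used in \cite{Mon}. Rejecting the atypical samples introduces a slight bias, which we cancel exactly by adjusting the densities.

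\begin{lemma}\label{L:lower}
If $0<c<c_*$, then $\gamma_r\geq\frac cr$ for all sufficiently large $r$.
\end{lemma}

\begin{proof}
Fix $0<\eps\leq1$ such that $c'\coloneqq(c+3\eps)(1+3\eps)<c_*$. Let $r$ be large in terms of $c$ and $\eps$, and let $n\coloneqq\lceil r^{5/4}\rceil$. Let $(p,g)$ be a normalised weighted graph on $V$ with defect at most $\frac cr$. We must show that it is $r$-decomposable, and we may assume that every $p_x$ is positive.

Choose $x_1,\dots,x_n$ independently according to $p$. Call the sample \emph{good} if $\sum_{j=1}^nh_{x_ix_j}\leq(c+2\eps)\frac nr$ for all $i\in[n]$. Fix $i$ and condition on $x_1$, $x_2$, and $x_i$. The terms with $j\in\{1,2,i\}$ contribute at most $3\leq\eps\frac nr$. The others are independent, lie in $[0,1]$, and have total mean at most $c\frac nr$. The Chernoff bound and a union bound over $i$ therefore give
\[\beta_{xy}\coloneqq\Prob(\text{good}\mid x_1=x,\ x_2=y)\geq1-ne^{-\Omega(r^{1/4})}\geq1-\frac\eps r\]
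for all $x,y\in V$, where the implied constant depends only on $c$ and $\eps$. Note that $\beta_{xy}=\beta_{yx}$.

For a good sample, let $f_{ij}\coloneqq(1-\frac\eps r)g_{x_ix_j}/\beta_{x_ix_j}$. Then $g_{x_ix_j}-\frac\eps r\leq f_{ij}\leq g_{x_ix_j}$, so $\sum_j(1-f_{ij})\leq(c+3\eps)\frac nr$. Lemma~\ref{L:small}, applied with $c'$, shows that $f\in\C_r([n])$. Since $f_{ij}=0$ whenever $x_i=x_j$, the map $i\mapsto x_i$ is injective on every $r$-set used in a decomposition of $f$. Hence the vector $\phi$ given by
\[\phi_{xy}\coloneqq\sum_{(i,j)\colon x_i=x,\ x_j=y}f_{ij}\]
lies in $\C_r(V)$. For any other sample, let $\phi\coloneqq0$. Then $\E[\phi]\in\C_r(V)$ and, by exchangeability,
\[\E[\phi_{xy}]=n(n-1)\bigl(1-\tfrac\eps r\bigr)p_xp_yg_{xy}.\]
So $(p,g)$ is $r$-decomposable.
\end{proof}

\subsection{From decompositions to random sets}

For the converse, we place a non-realisable weighted graph inside a larger one and consider how a random clique meets it.

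\begin{lemma}\label{L:upper}
If $c>c_*$, then $\gamma_r\leq\frac cr$ for all sufficiently large $r$.
\end{lemma}

\begin{proof}
Fix a non-realisable weighted graph on a set $U$ with defect at most $c$. For large $r$, extend it to a weighted graph $(p,g)$ of total vertex weight $r$ by adding vertices of weight at most $c$, each joined to all other vertices with density $1$. The defect is still at most $c$. It suffices to show that $(p,g)$ is not $r$-decomposable, since $(p/r,g)$ is normalised and has defect at most $\frac cr$.

If it is $r$-decomposable, then there are a random $r$-set $K$ and a number $\alpha$ such that $\Prob(x,y\in K)=\alpha p_xp_yg_{xy}$ for all $x\neq y$. Summing over $y$, and then over $x$, gives
\[(r-1)\Prob(x\in K)=\alpha p_x(r-a_x)\qquad\text{and}\qquad r(r-1)=\alpha\sum_xp_x(r-a_x).\]
As $0\leq a_x\leq c$, we obtain $\alpha=1+O(\frac1r)$ and $\Prob(x\in K)=p_x+O(\frac1r)$. So the moment vector of $K\cap U$ is within $O(\frac1r)$ of a fixed point outside the closed set $\R(U)$. This is impossible for large $r$.
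\end{proof}

\section{The case of arbitrary cliques}\label{sec:all}

Here we prove the weighted form of Theorem~\ref{T:all}. The argument is independent of Sections~\ref{sec:real} and~\ref{sec:large}.

\begin{lemma}\label{L:all}
For all $r\geq4$, every normalised weighted graph of defect at most $\frac1{3r}$ is $r$-decomposable.
\end{lemma}

We will decompose each neighbourhood into copies of $K_{r-1}$ by induction. Doing so covers each edge in proportion to the weight of the triangles containing it, so we first reweight the graph to correct for this. This is cheaper when the graph is close to regular. To arrange that, we remove cliques whose vertices all have spare degree, a standard step (see e.g.\ \cite{BKLMO}).

\begin{lemma}\label{L:clean}
Let $(p,g_0)$ be normalised, with positive vertex weights and defect at most $\gamma$. Then there is a weighted graph $(p,g)$ of defect at most $\gamma$ such that $g\leq g_0$, the weighted graph $(p,g_0-g)$ is $r$-decomposable, and $(p,g)$ satisfies
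\begin{equation}\label{E:clean}
\sum_xp_x(\gamma-a_x)\leq\tfrac14(r-1)\gamma^2.
\end{equation}
\end{lemma}

\begin{proof}
The choices of $g$ with all the properties other than \eqref{E:clean} form a non-empty compact set. Take one which minimises $\sum_{x,y}p_xp_yg_{xy}$. Let $Y\coloneqq\{x:a_x<\gamma\}$ and $s\coloneqq\sum_{x\in Y}p_x$. No $r$-subset of $Y$ has positive density on all its pairs, since we could otherwise remove a small multiple of this clique. The weighted form of Tur\'an's theorem \cite{MS} now gives $\sum_{x,y\in Y}p_xp_yh_{xy}\geq\frac{s^2}{r-1}$. Hence the left side of \eqref{E:clean} is at most $\gamma s-\frac{s^2}{r-1}\leq\frac14(r-1)\gamma^2$.
\end{proof}

For the rest of the section, let $\gamma\coloneqq\frac1{3r}$. Set $(\beta,t)\coloneqq(\frac18,\frac12)$ if $r=4$ and $(\beta,t)\coloneqq(\frac1{3r-2},\frac14)$ if $r\geq5$. Let $B\coloneqq1+t\beta$ and $D\coloneqq t\beta(1-\beta)$. We will need the inequalities
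\begin{gather}
\beta-\gamma+\tfrac14B(r-1)\gamma^2\leq D,\label{E:a}\\
B\beta\leq t(1-\beta)^2,\label{E:b}\\
\gamma+\frac{(1+t)\beta^2}{1-2\beta}\leq\frac\beta B.\label{E:c}
\end{gather}
For $r=4$, they read $\frac{145}{3072}\leq\frac7{128}$, $\frac{17}{128}\leq\frac{49}{128}$, and $\frac{11}{96}\leq\frac2{17}$.

For $r\geq5$, we have $\beta\leq\frac1{13}$ and $\gamma=\frac{\beta}{1+2\beta}\leq\frac1{15}$. Since $\beta-\gamma=2\beta\gamma$ and $B\gamma\leq\beta$, the left side of \eqref{E:a} is at most $\frac{2\beta}{15}+\frac\beta{12}<\frac{3\beta}{13}\leq D$. Next, \eqref{E:b} holds as $B\beta\leq\frac2{13}<\frac{36}{169}$. Finally, \eqref{E:c} rearranges to $10\beta^2+101\beta\leq8$, which is true for $\beta\leq\frac1{13}$.

\begin{lemma}\label{L:scale}
Let $(p,g)$ be normalised, with defect at most $\gamma$, and suppose that it satisfies \eqref{E:clean}. Then there are a normalised weighted graph $(q,f)$ of defect at most $\beta$ and a constant $C>0$ such that, for all $x,y$,
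\[\sum_zq_xq_yq_zf_{xy}f_{xz}f_{yz}=Cp_xp_yg_{xy}.\]
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of normalised weighted graphs $(q,f)$ on $V$ such that $q_x\leq Bp_x$ and $\sum_yp_y(1-f_{xy})\leq\frac\beta B$ for all $x$. It is compact and convex, and it contains $(p,g)$ by \eqref{E:c}. For $(q,f)\in\mathcal X$, let
\begin{gather*}
b_x\coloneqq\sum_zq_z(1-f_{xz})\leq\beta,\qquad d_x\coloneqq1-b_x,\qquad Z\coloneqq\sum_x\frac{p_x}{d_x},\\
J_{xy}\coloneqq\sum_zq_z(1-f_{xz})(1-f_{yz}),\qquad N_{xy}\coloneqq\sum_zq_zf_{xz}f_{yz}.
\end{gather*}
Then $N_{xy}=1-b_x-b_y+J_{xy}\geq1-2\beta$. With $\rho\coloneqq\beta^2/(1-\beta)^2$, we also have
\begin{equation}\label{E:N}
N_{xy}-(1-\rho)d_xd_y=J_{xy}-b_xb_y+\rho d_xd_y\geq0.
\end{equation}
We may thus define a normalised weighted graph $(q',f')$, depending continuously on $(q,f)$, by
\[q'_x\coloneqq\frac{p_x}{Zd_x}\qquad\text{and}\qquad f'_{xy}\coloneqq g_{xy}\frac{(1-\rho)d_xd_y}{N_{xy}}.\]
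Let $\mathcal X_0\coloneqq\{(q,f)\in\mathcal X:f\leq g\}$, which is also non-empty, compact, and convex. We claim that this map sends $\mathcal X_0$ to itself. By \eqref{E:N}, we have $f'\leq g$.

Let $(q,f)\in\mathcal X_0$. Using $f\leq g$ and $q\leq Bp$, and then \eqref{E:clean} and \eqref{E:a}, we get
\[\sum_yp_yb_y\geq\sum_zq_za_z\geq\gamma-B\sum_zp_z(\gamma-a_z)\geq\beta-D.\]
Thus $\sum_yp_yd_y\leq1-\beta+D=B(1-\beta)$. Jensen's inequality gives $Z^{-1}\leq B(1-\beta)$, and so $q'_x\leq Bp_x$.

Next, $\sum_yp_yJ_{xy}\leq\beta b_x$. Summing \eqref{E:N} over $y$ with weights $p_y$ therefore gives
\[\sum_yp_y\bigl(N_{xy}-(1-\rho)d_xd_y\bigr)\leq b_xD+(1-b_x)\frac{B\beta^2}{1-\beta}\leq\beta D+B\beta^2=(1+t)\beta^2,\]
where we used that the middle expression is non-decreasing in $b_x$ by \eqref{E:b}. It follows from \eqref{E:c} that
\[\sum_yp_y(1-f'_{xy})\leq a_x+\frac{(1+t)\beta^2}{1-2\beta}\leq\frac\beta B.\]
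This proves the claim.

By Brouwer's theorem, the map has a fixed point $(q,f)\in\mathcal X_0$. It has defect at most $\beta$ and satisfies $q_xq_yf_{xy}N_{xy}=(1-\rho)Z^{-2}p_xp_yg_{xy}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:all}]
We use induction on $r$. After deleting vertices of weight $0$ and applying Lemma~\ref{L:clean}, we may assume that $(p,g)$ satisfies \eqref{E:clean}. Take $(q,f)$ and $C$ from Lemma~\ref{L:scale}, and let $T_{xyz}\coloneqq q_xq_yq_zf_{xy}f_{xz}f_{yz}$.

For each $z$, consider the weighted graph with vertex weights $q_xf_{xz}$ and densities $f$. It has total weight at least $1-\beta$, so after normalising it has defect at most $\frac\beta{1-\beta}$. For $r\geq5$, this bound equals $\frac1{3(r-1)}$, and the weighted graph is $(r-1)$-decomposable by induction. For $r=4$, the bound equals $\frac17$, and the same conclusion holds since $\gamma_3=\frac14$ by \cite{DP} and Lemma~\ref{L:weighted}. (The earlier bound $\delta_{K_3}\leq0.82733$ from \cite{DP21} would also suffice.)

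So there are weights $\omega^z_K\geq0$ on the $(r-1)$-sets with $\sum_{K\ni x,y}\omega^z_K=T_{xyz}$ for all $x\neq y$. No set of positive weight contains $z$, and $\sum_{K\ni x}\omega^z_K=\frac1{r-2}\sum_yT_{xyz}$. For each $z$ and $K$, place weight $\omega^z_K$ on $K\cup\{z\}$. A pair $xy$ receives $\sum_zT_{xyz}$ from the choices $z\notin\{x,y\}$, and $\frac1{r-2}$ times this amount from each of $z=x$ and $z=y$. Its total is $\frac{r}{r-2}Cp_xp_yg_{xy}$, so $(p,g)$ is $r$-decomposable.
\end{proof}

\section{Proofs of the main results and concluding remarks}\label{sec:conclusion}

\subsection{Cliques}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Since $\lambda(p,g)$ is at most the defect, Theorem~\ref{T:real} gives $c_*\geq\frac23$.

For the upper bound, take two vertices of weight $\frac1{\sqrt2}$ joined with density $s<2\sqrt2-2$. A realisation $S$ would satisfy $\Prob(S\neq\emptyset)=\sqrt2-\frac s2>1$, so none exists. The defect is $\frac{2-s}{\sqrt2}$, which tends to $2\sqrt2-2$ as $s$ does. Hence $c_*\leq2\sqrt2-2$.

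Finally, Lemmas~\ref{L:lower} and~\ref{L:upper} show that $r\gamma_r\to c_*$, and $\delta_{K_r}=1-\gamma_r$ by Lemma~\ref{L:weighted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:all}]
Apply Lemma~\ref{L:all} to the normalised weighted graph corresponding to the given graph. The bound on $\delta_{K_r}$ then follows from Theorem~\ref{T:reduction}.
\end{proof}

\subsection{Other graphs}

\begin{proof}[Proof of Corollary~\ref{C:F}]
The upper bound follows from Theorems~\ref{T:reduction}, \ref{T:main}, and~\ref{T:all}. For the lower bound, take a complete $(\chi-1)$-partite graph whose parts have a common size divisible by $2e(F)$. It is $F$-divisible and contains no copy of $F$.
\end{proof}

\subsection{The value of the limit}

The authors of \cite{DHLP} left open whether their construction is asymptotically optimal. By Theorem~\ref{T:main}, it fails to be optimal precisely when some finite weighted graph of defect less than $2\sqrt2-2$ is not realisable. We know of no such example and expect that there is none.

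\begin{conj}
We have $c_*=2\sqrt2-2$. Equivalently, $\delta_{K_r}=1-\frac{2\sqrt2-2+o(1)}r$.
\end{conj}

Our constant $\frac23$ comes from the constant $\frac12$ in Lemma~\ref{L:triangles}. That lemma is tight for a balanced complete bipartite graph. The non-neighbours of every vertex look approximately like this when the complement of the host is the line graph of a triangle-free regular graph of large degree. An improvement along these lines would therefore require a different choice of $(p^z,g^z)$ for such hosts.

\begin{thebibliography}{99}

\bibitem{AS} R.~V. Ambartzumian and H.~S. Sukiasian. Inclusion-exclusion and point processes. \emph{Acta Appl. Math.}, 22:15--31, 1991.

\bibitem{BKLMO} B.~Barber, D.~K\"uhn, A.~Lo, R.~Montgomery, and D.~Osthus. Fractional clique decompositions of dense graphs and hypergraphs. \emph{J. Combin. Theory Ser. B}, 127:148--186, 2017.

\bibitem{Bol} B.~Bollob\'as. On complete subgraphs of different orders. \emph{Math. Proc. Cambridge Philos. Soc.}, 79:19--24, 1976.

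\bibitem{DHLP} M.~Delcourt, C.~Henderson, T.~Lesgourgues, and L.~Postle. Beyond Nash-Williams: counterexamples to clique decomposition thresholds for all cliques larger than triangles. arXiv:2508.20819.

\bibitem{DP21} M.~Delcourt and L.~Postle. Progress towards Nash-Williams' conjecture on triangle decompositions. \emph{J. Combin. Theory Ser. B}, 146:382--416, 2021.

\bibitem{DP} M.~Delcourt and L.~Postle. A proof of Nash-Williams' conjecture. arXiv:2606.11178.

\bibitem{GKLMO} S.~Glock, D.~K\"uhn, A.~Lo, R.~Montgomery, and D.~Osthus. On the decomposition threshold of a given graph. \emph{J. Combin. Theory Ser. B}, 139:47--127, 2019.

\bibitem{GH} B.~Granet and D.~Horsley. Determining decomposition thresholds for long odd cycles. arXiv:2606.21548.

\bibitem{GHS} B.~Granet, D.~Horsley, and J.~N. Santrio. A note on decompositions into 3-chromatic graphs. arXiv:2610.41266.

\bibitem{HHW} J.~Hou, C.~Hu, and H.~Wang. On decomposition thresholds for odd cycles. arXiv:2610.23471.

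\bibitem{KLS} T.~Kuna, J.~L. Lebowitz, and E.~R. Speer. Realizability of point processes. \emph{J. Stat. Phys.}, 129:417--439, 2007.

\bibitem{Mon} R.~Montgomery. Fractional clique decompositions of dense graphs. \emph{Random Structures Algorithms}, 54:779--796, 2019.

\bibitem{MS} T.~S. Motzkin and E.~G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.}, 17:533--540, 1965.

\bibitem{Wil} R.~M. Wilson. Decompositions of complete graphs into subgraphs isomorphic to a given graph. In \emph{Proceedings of the Fifth British Combinatorial Conference}, pages 647--659, 1976.

\end{thebibliography}

\end{document}
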